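\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bC}{\mathbf C}
\newcommand{\one}{\mathbf 1}
\newcommand{\pd}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\jp}[1]{\langle#1\rangle}
\newcommand{\sT}{\mathsf T}
\newcommand{\sS}{\mathsf S}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sD}{\mathsf D}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Recovery of anisotropic stiffness tensors and densities]{Recovery of slowly varying anisotropic stiffness tensors and densities in elastic wave equations from boundary data}
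\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the recovery of the density $\rho$ and the stiffness tensor $\bC$ in the system $\rho\pd_t^2u-\operatorname{div}(\bC\nabla u)=0$ on $Q=(0,T)\times\Omega$, with $\Omega$ a bounded domain of $\R^n$, $n\geq2$, from the Dirichlet-to-Neumann map. We prove uniqueness and H\"older stability for coefficients that are bounded in $\mathcal C^4$ and have a small gradient. No material symmetry is assumed, so for $n=3$ there are $22$ unknown functions. The anisotropy may be strong, the wave speeds may cross, and the coefficients need not be known on the boundary. In particular, uniqueness holds for general $\mathcal C^4$ media in sufficiently small bodies.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the problem}
Let $\Omega\subset\R^n$, $n\geq2$, be a bounded connected open set with smooth boundary, and put $Q=(0,T)\times\Omega$, $\Sigma=(0,T)\times\pd\Omega$. Let $\E$ be the vector space of pairs $m=(\rho,\bC)$, where $\rho\in\R$ and $\bC$ is a real tensor with
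\[\bC_{ijkl}=\bC_{jikl}=\bC_{klij}.\]
A \emph{medium} is a function with values in $\E$. Its displacement field solves
\begin{equation}\label{wave}
\rho(x)\pd_t^2u_i-\sum_{j,k,l}\pd_j\big(\bC_{ijkl}(x)\pd_lu_k\big)=0\quad\text{in }Q,\qquad i=1,\dots,n.
\end{equation}
Given $f$ on $\Sigma$, let $u$ be the solution with $u_{|\Sigma}=f$ and zero initial data. The Dirichlet-to-Neumann map $\Lambda_m$ sends $f$ to the traction $(\bC\nabla u)\nu$ on $\Sigma$, where $\nu$ is the outward unit normal. We ask whether $\Lambda_m$ determines $m$.

\subsection{Physical and mathematical motivations}
This is the basic uniqueness question of seismic imaging and ultrasonic testing. Rocks, crystals and composites are anisotropic, and their symmetry class is seldom known beforehand.

The usual tools for hyperbolic inverse problems meet two obstacles here. The Boundary Control method needs the speed of unique continuation to match the speed of propagation, which fails when several wave speeds are present. Methods based on rays need characteristics of constant multiplicity. An arbitrarily small anisotropic perturbation of a homogeneous isotropic solid can destroy this property, since it splits the two shear speeds in some directions and not in others.

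\subsection{State of the art}
For isotropic media, Rachele \cite{R1,R2} recovered the wave speeds and the density under geometric conditions on the rays. Stefanov, Uhlmann and Vasy \cite{SUV} and Bhattacharyya \cite{Bh} obtained results of this kind under a convex foliation condition. Mazzucato and Rachele \cite{MR} and de Hoop, Uhlmann and Vasy \cite{HUV} recovered some of the parameters of transversely isotropic media.

The results closest to ours are those of de Hoop, Nakamura and Zhai \cite{HNZ}, on piecewise analytic media in certain symmetry classes, and of C\^arstea, Nakamura and Oksanen \cite{CNO}, on piecewise constant media with general anisotropy. The recovery of a generic constant tensor from part of its slowness surface is treated in \cite{HILV}, and possible gauge invariances of $\Lambda_m$ are discussed in \cite{IS}. For linearized problems, see \cite{BB,SH} on the imaging of singularities from scattered waves, and \cite{YZ} on transversely isotropic perturbations of an isotropic solid.

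There has been recent progress for scalar anisotropic equations. Oksanen, Rakesh and Salo \cite{ORS} solved the Lorentzian Calder\'on problem when one metric is close to the Minkowski metric, and the preprint \cite{OA} treats the smooth elliptic problem. These works do not concern systems with several speeds.

We know of no earlier uniqueness theorem for general anisotropic media that are neither piecewise constant nor piecewise analytic, even among media close to one homogeneous isotropic solid.

\subsection{Main result}
For $a,b\in\R^n$, let $\bC(a,b)$ be the matrix with $(i,k)$ entry $\sum_{j,l}\bC_{ijkl}a_jb_l$. Fix $c_0>0$ and $M\geq1$, and consider the compact set
\[\E_0=\{m\in\E:\ |m|\leq M,\ \rho\geq M^{-1},\ \bC(k,k)\geq c_0^2\rho|k|^2\text{ for all }k\in\R^n\}.\]
Thus $c_0$ is a lower bound for the phase speeds. We only require strong ellipticity, which is weaker than positivity of the elastic energy. The admissible media are
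\[\mathcal A_\eps=\{m\in\mathcal C^4(\overline\Omega;\E):\ m(\overline\Omega)\subset\E_0,\ \norm{m}_{\mathcal C^4}\leq M,\ \norm{\nabla m}_{L^\infty}\leq\eps\}.\]
The operator norm $\norm{\cdot}_*$ is defined in Section 2.

\begin{Thm}\label{main}
Let $T>2\operatorname{Diam}(\Omega)/c_0$. There exist $\eps>0$ and $C>0$, depending only on $\Omega,T,c_0,M$, such that all $m_1,m_2\in\mathcal A_\eps$ satisfy
\begin{equation}\label{stab}
\norm{m_1-m_2}_{L^\infty(\Omega)}\leq C\norm{\Lambda_{m_1}-\Lambda_{m_2}}_*^{1/6}.
\end{equation}
In particular, $\Lambda_{m_1}=\Lambda_{m_2}$ implies $\rho_1=\rho_2$ and $\bC_1=\bC_2$.
\end{Thm}

Both media are unknown, and they are not assumed to be close to each other. There is no gauge ambiguity. The dilation $m\mapsto m(r\,\cdot)$ multiplies the gradient by $r$, so the theorem has the following consequence.

\begin{cor}
With $\Omega,T,c_0,M$ as above, there is $r_0>0$ such that, for $0<r<r_0$, the Dirichlet-to-Neumann map on $(0,rT)\times\pd(r\Omega)$ is injective on the set of all $\E_0$-valued media on $r\overline\Omega$ with $\mathcal C^4$ norm at most $M$.
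\end{cor}

The restriction on the gradient is a real limitation. We do not settle the problem for media with large variations, and our value of $\eps$ is not explicit.

Our use of a linear weight in Section 3 follows Kian's work on time-dependent damping coefficients \cite{Ki}. There, a coefficient is mollified at a scale that is a power of the large parameter, and the resulting errors are controlled by Carleman estimates with linear weight. We mollify the whole generator of the evolution in a similar way. We then apply a linear weight twice, first in the frequency variable and then in the space variable. This confines an elastic wave packet to a narrow cone without separating modes of nearly equal speed. The estimate is related to the conjugation method of Combes and Thomas \cite{CT} and to the velocity bounds of quantum scattering theory \cite{HSS}.

Two packets with different velocities interact for about one period, and their product measures one frequency band of $m_1-m_2$ at one point. This is the principle of linearized seismic imaging \cite{BB,SH}, which we use inside an exact nonlinear identity. It remains to show that such products detect every component of $m_1-m_2$. We prove this for every strongly elliptic medium in Proposition \ref{span}, by a commutator argument in the formalism of Stroh \cite{St,Ti}.

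\subsection{Outline}
Section 2 defines the data and gives the integral identity. Section 3 contains the estimate with linear weight. In Section 4 we extend, rescale and freeze the coefficients. Section 5 is devoted to plane waves and wave packets, and Theorem \ref{main} is proved in Section 6.

\section{Preliminary results}

The symmetries of $\bC$ give
\begin{equation}\label{sym}
\bC(a,b)^\top=\bC(b,a),\qquad \bC(a,b)c=\bC(a,c)b.
\end{equation}
A trilinear form that is symmetric in its first two arguments and antisymmetric in its last two vanishes. Applying this to the indices $i,j,l$ of $\bC_{ijkl}$, we get
\begin{equation}\label{chr}
\bC(k,k)=0\ \text{ for all }k\in\R^n\quad\Longrightarrow\quad\bC=0.
\end{equation}
The dot product is always bilinear. For vector fields $u,w$ we put
\[m[u,w]=\sum_{i,j,k,l}\bC_{ijkl}\,\pd_lu_k\,\pd_jw_i-\rho\,\pd_tu\cdot\pd_tw .\]
This expression is linear in $m$ and symmetric in $u,w$.

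For a constant medium in $\E_0$, Plancherel's formula bounds the elastic energy on $H^1(\R^n)$ from below by $c_0^2M^{-1}\norm{\nabla u}_{L^2}^2$. Half of this bound persists under small perturbations in $L^\infty$. It therefore holds on $H^1_0(\Omega)$ for $m\in\mathcal A_\eps$ with $\eps$ small. By \cite[Chapter 3, Section 8]{LM}, the system \eqref{wave} with a source $F\in L^2(Q)$ and zero initial and boundary data then has a unique solution in $\mathcal C([0,T];H^1_0)\cap\mathcal C^1([0,T];L^2)$. It satisfies
\begin{equation}\label{energy}
\sup_t\norm{\nabla_{t,x}u(t)}_{L^2}\leq C\int\norm{F(t)}_{L^2}dt,
\end{equation}
with a constant that is unchanged by dilations of space-time.

Let $f,g\in H^2(\Sigma)$, with $f$ vanishing near $t=0$ and $g$ vanishing near $t=T$. Subtracting the harmonic extension of $f(t,\cdot)$, we obtain a unique solution $u\in H^1(Q)$ of \eqref{wave} that equals $f$ on $\Sigma$ and vanishes near $t=0$. We define
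\[\langle\Lambda_mf,g\rangle=\int_Qm[u,w]\,dxdt,\]
where $w\in H^1(Q)$ is any extension of $g$ that vanishes near $t=T$. The norm $\norm{\cdot}_*$ is the norm of this bilinear form when $f$ and $g$ are measured in $H^2(\Sigma)$.

\begin{prop}\label{ident}
Let $u_1$ solve \eqref{wave} for $m_1$, with trace $f$, and vanish near $t=0$. Let $u_2$ solve \eqref{wave} for $m_2$, with trace $g$, and vanish near $t=T$. Then
\[\int_Q(m_1-m_2)[u_1,u_2]\,dxdt=\langle(\Lambda_{m_1}-\Lambda_{m_2})f,g\rangle .\]
\end{prop}

\begin{proof}
Take $w=u_2$ in the definition of both maps. If $\tilde u$ is the solution for $m_2$ with data $f$, then $u_1-\tilde u$ vanishes on $\Sigma$ and near $t=0$. The equation for $u_2$ gives $\int_Qm_2[u_1-\tilde u,u_2]=0$, and the identity follows.
\end{proof}

\section{Carleman estimates}

Let $X$ be a self-adjoint operator on a Hilbert space. For a bounded operator $A$, put $A^\sigma=e^{i\sigma X}Ae^{-i\sigma X}$. When $\sigma\mapsto A^\sigma$ is of class $\mathcal C^N$ in norm, we write
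\[|A|_{X,N}=\norm{\pd_\sigma^NA^\sigma}.\]
This number is independent of $\sigma$, and it is the norm of the $N$-th commutator of $A$ with $X$.

\begin{Thm}\label{carl}
There are absolute constants $C_0$ and $C_N$, $N\geq1$, for which the following statements hold for all $a\in\R$ and $\ell,R>0$.

\noindent{\rm(i)} We have $\norm{\one(X\geq a+\ell)A\one(X\leq a)}\leq C_N\ell^{-N}|A|_{X,N}$.

\noindent{\rm(ii)} Let $H(s)$ be a norm continuous family of bounded self-adjoint operators with $|H(s)|_{X,1}\leq c$ and $|H(s)|_{X,N}\leq c_N$. If $i\pd_s\mathcal U=H(s)\mathcal U$ and $\mathcal U(0)=I$, then
\[\norm{\one(X\geq a+R+C_0c|s|)\,\mathcal U(s)\,\one(X\leq a)}\leq e^{-R/\ell}+C_Nc_N|s|\ell^{-N}.\]
\end{Thm}

\begin{proof}
Fix a real even function $\varrho$ whose Fourier transform belongs to $\mathcal C_0^\infty(-1,1)$ and equals $1$ near $0$. It extends to an entire function, and $C_0=\sup_{|y|\leq1}\norm{\varrho(\cdot+iy)}_{L^1(\R)}$ is finite. We mollify $A$ by setting
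\[A_\ell(z)=\int_\R\ell\varrho(\ell(\sigma-z))A^\sigma d\sigma,\quad z\in\mathbb C,\qquad A_\ell=A_\ell(0).\]
The moments of $\varrho$ of positive order vanish, so Taylor's formula gives
\begin{equation}\label{moll}
\norm{A-A_\ell}\leq C_N\ell^{-N}|A|_{X,N}.
\end{equation}
The function $\sigma\mapsto\one(X\geq a+\ell)A^\sigma\one(X\leq a)$ contains only frequencies at least $\ell$. Hence $\one(X\geq a+\ell)A_\ell\one(X\leq a)=0$, and (i) follows.

For (ii), let $\mathcal U_\ell(s,z)$ be the propagator generated by $H(s)_\ell(z)$. It is entire in $z$, and for real $z$ it equals $e^{izX}\mathcal U_\ell(s,0)e^{-izX}$. Test this equality between vectors with bounded spectral support for $X$, and continue it analytically to $z=-i/\ell$. This gives
\[e^{X/\ell}\,\mathcal U_\ell(s,0)\,e^{-X/\ell}=\mathcal U_\ell(s,-i/\ell).\]
For $|\operatorname{Im}z|\leq1/\ell$, an integration by parts shows that $\norm{\pd_zH(s)_\ell(z)}\leq C_0c$. Thus $H(s)_\ell(-i/\ell)$ differs from the self-adjoint operator $H(s)_\ell$ by at most $C_0c/\ell$. Gr\"onwall's lemma now gives the estimate with linear weight
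\[\norm{e^{(X-C_0c|s|)/\ell}\,\mathcal U_\ell(s,0)\,e^{-X/\ell}}\leq1 .\]
This proves (ii) for $\mathcal U_\ell(s,0)$, with right-hand side $e^{-R/\ell}$. By \eqref{moll} and Duhamel's formula, $\norm{\mathcal U(s)-\mathcal U_\ell(s,0)}\leq C_Nc_N|s|\ell^{-N}$.
\end{proof}

\section{Approximation of the coefficients}

In Sections 4 and 5 we fix a constant medium $m_0=(\rho_0,\bC_0)\in\E_0$ and a number $M'\geq M$. We consider media on $\R^n$ that are constant outside a compact set and satisfy
\begin{equation}\label{H}
\norm{m-m_0}_{\mathcal C^1(\R^n)}\leq\eps,\qquad\norm{m}_{\mathcal C^4(\R^n)}\leq M'.
\end{equation}
A medium on $\overline\Omega$ that is close to $m_0$ in $\mathcal C^1$ and bounded by $M$ in $\mathcal C^4$ has such an extension, with $M'$ depending only on $\Omega$ and $M$. For $x_0\in\R^n$ and $\lambda\geq1$ we use the variables
\begin{equation}\label{scale}
s=\lambda(t-T/2),\qquad y=\lambda(x-x_0),\qquad m^\lambda(y)=m(x_0+y/\lambda).
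\end{equation}
In these variables \eqref{wave} becomes the same system for the medium $m^\lambda$. We write $D_j=-i\pd_{y_j}$ and $\jp y=(1+|y|^2)^{1/2}$. Constants will never depend on $x_0$, $\lambda$, $\eps$ or the particular medium.

For $m$ in a small ball around $m_0$ in $L^\infty(\R^n;\E)$, let
\[L_m=-\rho^{-1/2}\operatorname{div}\big(\bC\nabla(\rho^{-1/2}\,\cdot\,)\big)\]
be the nonnegative self-adjoint operator on $L^2(\R^n;\mathbb C^n)$ defined by its quadratic form.

\begin{lem}\label{fc}
Let $F\in\mathcal C_0^\infty(0,\infty)$, and let $A_m$ be one of the operators $F(L_m)$, $\rho^{-1/2}F(L_m)$, $\pd_{y_l}\rho^{-1/2}F(L_m)$. For $m,m'$ in this ball and all $N\geq0$,
\begin{gather}
|A_m|_{y_j,N}\leq C_N,\qquad |A_m-A_{m'}|_{y_j,N}\leq C_N\norm{m-m'}_{L^\infty},\label{fc1}\\
\norm{(A_m-A_{m'})\jp y^{-1}}\leq C\norm{\jp y^{-1}(m-m')}_{L^\infty}.\label{fc2}
\end{gather}
If $m$ satisfies \eqref{H}, then
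\begin{equation}\label{fc3}
|A_{m^\lambda}|_{D_j,1}\leq C\eps\lambda^{-1},\qquad|A_{m^\lambda}|_{D_j,4}\leq C\lambda^{-4}.
\end{equation}
\end{lem}

\begin{proof}
The operator $\mathcal R=(\rho-\operatorname{div}\bC\nabla)^{-1}$ is bounded from $H^{-1}$ to $H^1$, and $B=(1+L_m)^{-1}=\rho^{1/2}\mathcal R\rho^{1/2}$. We can write
\[F(L_m)=\int_\R g(\tau)e^{i\tau B}d\tau,\qquad\rho^{-1/2}F(L_m)=\mathcal R\rho^{1/2}F_1(L_m),\]
where $g$ is a Schwartz function and $F_1(\mu)=(1+\mu)F(\mu)$. Conjugation by $e^{i\theta\cdot y}$ replaces $\nabla$ by $\nabla-i\theta$. The conjugated operator $\mathcal R$ depends smoothly on $(m,\theta)\in L^\infty\times\R^n$ near $(m_0,0)$, with bounded derivatives. Since $B$ stays self-adjoint, Duhamel's formula bounds each derivative of $e^{i\tau B}$ by a polynomial in $\tau$. Hence $e^{i\theta\cdot y}A_me^{-i\theta\cdot y}$ is smooth in $(m,\theta)$ with bounded derivatives. This proves \eqref{fc1}.

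Conjugation by $e^{i\sigma D_j}$ translates the medium, so \eqref{fc3} follows from the chain rule.

Finally, the same formulas express the derivative of $A_m$ in a direction $\dot m$ as a sum of integrals of products $A'\dot m_\alpha A''$, where $\dot m_\alpha$ is a component of $\dot m$. The operators $A'$, $A''$ and $[y_j,A'']$ are bounded, with polynomial bounds in $\tau$. Therefore $\jp yA''\jp y^{-1}$ is bounded, and \eqref{fc2} follows by integration from $m'$ to $m$.
\end{proof}

Given $f_0\in\mathcal C_0^\infty(0,\infty)$ and a Schwartz function $\Phi$, we define
\begin{equation}\label{packet}
U_m(s)=e^{-is\sqrt{L_m}}f_0(L_m)\Phi,\qquad u_m=\rho^{-1/2}U_m .
\end{equation}
Then $u_m$ solves the elastic system for $m$ on $\R^{1+n}$. Choose real functions $f,G\in\mathcal C_0^\infty(0,\infty)$ with $f=1$ on $\operatorname{supp}f_0$ and $G(\mu)=\sqrt\mu$ on $\operatorname{supp}f$. We have $U_m(s)=e^{-isG(L_m)}U_m(0)$ and
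\begin{equation}\label{du}
u_m=\rho^{-1/2}f(L_m)U_m,\quad\pd_su_m=-i\rho^{-1/2}G(L_m)U_m,\quad\nabla u_m=\nabla\rho^{-1/2}f(L_m)U_m.
\end{equation}
We write $du=(\pd_su,\nabla u)$. Under \eqref{H}, elliptic regularity shows that the derivatives of $u_{m^\lambda}$ in $(s,y)$ of order at most $3$ are bounded in $L^2(\R^n)$, uniformly in $s$.

\begin{lem}\label{freeze}
If $m$ satisfies \eqref{H}, then for all $s\in\R$,
\[\norm{du_{m^\lambda}(s)-du_{m(x_0)}(s)}_{L^2}\leq C\lambda^{-1}\jp s^2,\qquad\norm{du_{m(x_0)}(s)-du_{m_0}(s)}_{L^2}\leq C\eps\jp s.\]
\end{lem}

\begin{proof}
For two media $a$ and $b$, Duhamel's formula gives
\[\norm{U_a(s)-U_b(s)}\leq\norm{(f_0(L_a)-f_0(L_b))\Phi}+\Big|\int_0^s\norm{(G(L_a)-G(L_b))U_b(\sigma)}d\sigma\Big|.\]
By \eqref{fc1} we have $\norm{\jp yU_b(\sigma)}\leq C\jp\sigma$. The first estimate now follows from \eqref{fc2}, \eqref{du} and the bound $|m^\lambda(y)-m(x_0)|\leq C|y|/\lambda$. The second follows from \eqref{fc1} and \eqref{du}.
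\end{proof}

\section{Geometric optics solutions}

\subsection{Plane waves}
Put $\Gamma(k)=\rho_0^{-1}\bC_0(k,k)$. A \emph{plane wave} of $m_0$ is a pair $(p,w)$ of real vectors with $w\neq0$ and $\Gamma(p)w=w$. Then $|p|\leq1/c_0$, and $wF(t-p\cdot x)$ solves \eqref{wave} for every profile $F$.

We call $(p,w)$ \emph{regular} if the eigenvalue $1$ of $\Gamma(p)$ continues to an eigenvalue $\omega(k)^2$ of constant multiplicity for $k$ near $p$. The function $\omega>0$ and the spectral projection $\Pi(k)$ are then smooth, and we extend them by homogeneity. The group velocity $v=\nabla\omega(p)$ satisfies $v\cdot p=1$, so $|v|\geq c_0$.

Two plane waves $(p_1,w_1)$, $(p_2,w_2)$ define a linear form on $\E$,
\begin{equation}\label{b}
b(m)=w_2\cdot\bC(p_2,p_1)w_1-\rho\,w_1\cdot w_2,\qquad m=(\rho,\bC).
\end{equation}
For a unit vector $e$, we say that they form an \emph{$e$-couple} if both are regular, $p_1-p_2$ is a positive multiple of $e$, and their group velocities differ.

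\begin{prop}\label{span}
For every $m_0\in\E_0$ and every unit vector $e$, the forms \eqref{b} of the $e$-couples span $\E^*$.
\end{prop}

\begin{proof}
\emph{Step 1: the Stroh matrix.} For $\eta\in e^\perp$, put $\sT=\bC_0(e,e)$, $\sS=\bC_0(e,\eta)$, $\sQ=\bC_0(\eta,\eta)$, and
\[N=\begin{pmatrix}N_1&N_2\\N_3+\rho_0&N_1^\top\end{pmatrix},\qquad J=\begin{pmatrix}0&I\\I&0\end{pmatrix},\]
where
\[N_1=-\sT^{-1}\sS,\qquad N_2=\sT^{-1},\qquad N_3=\sS^\top\sT^{-1}\sS-\sQ.\]
A vector $\zeta=(w,\tau)$ satisfies $N\zeta=\sigma\zeta$ exactly when $\tau=(\sS+\sigma\sT)w$ and $\Gamma(\eta+\sigma e)w=w$. The matrix $JN$ is symmetric, and
\begin{equation}\label{ham}
\zeta\cdot JN\zeta=(\tau-\sS w)\cdot\sT^{-1}(\tau-\sS w)+w\cdot(\rho_0-\sQ)w .
\end{equation}
For small $\eta$ this form is positive definite, and $N$ is symmetric with respect to it. So $N$ is diagonalizable with real eigenvalues.

Restrict $\eta$ further to a nonempty open set on which the number of distinct eigenvalues is maximal. There the eigenvalues $\sigma_\alpha(\eta)$ have constant multiplicities and are smooth, as are the eigenspaces. Put $p_\alpha=\eta+\sigma_\alpha(\eta)e$.

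These plane waves are regular. Indeed, if $z$ is tangent to the graph $\eta\mapsto p_\alpha$, differentiation of $\Gamma(p_\alpha)w=w$ gives $w\cdot\pd_z\Gamma w=0$. The radial derivative instead gives $2|w|^2$. Hence $(\omega,\eta)\mapsto\omega p_\alpha(\eta)$ is a local diffeomorphism, and $\omega^2$ is an eigenvalue of $\Gamma$ of constant multiplicity on its image.

The velocity $v_\alpha$ is normal to the graph, so $v_\alpha\cdot e\neq0$. If $v_\alpha=v_\beta$, then $v_\alpha\cdot(p_\alpha-p_\beta)=1-1=0$, which forces $\sigma_\alpha=\sigma_\beta$. Thus any two eigenvectors with $\sigma_\alpha>\sigma_\beta$ give an $e$-couple.

\smallskip
\emph{Step 2: a commutation relation.} Suppose that $m=(\rho,\bC)\in\E$ is annihilated by all these forms. We use a dot for the derivative at $m_0$ in the direction $m$. Differentiating \eqref{ham} and polarizing, we find
\[\zeta_\beta\cdot J\dot N\zeta_\alpha=-b(m)=0\]
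for eigenvectors with distinct eigenvalues. The eigenspaces of $N$ are mutually orthogonal for the nondegenerate form $J$. So $\dot N$ preserves each of them, and $[N,\dot N]=0$. This identity is polynomial in $\eta$, so it holds on all of $e^\perp$.

By \eqref{sym}, $\sS e=\sT\eta$ and $\sQ e=\sS^\top\eta$. Hence $N_1e=-\eta$ and $N_3e=0$. These relations hold for every medium near $m_0$, so $\dot N_1e=\dot N_3e=0$. With $a=\rho/\rho_0$, we can therefore write
\begin{equation}\label{AD}
\dot N-aN=\begin{pmatrix}\sA&\sB\\\sD&\sA^\top\end{pmatrix},\qquad\sA e=a\eta,\qquad\sD e=0.
\end{equation}
Here $\sB$, $\sA$, $\sD$ are homogeneous in $\eta$ of degrees $0$, $1$, $2$, and $\sD$ is symmetric. Since this matrix commutes with $N$,
\begin{align*}
N_1\sA+N_2\sD&=\sA N_1+\sB(N_3+\rho_0),\\
N_1\sB+N_2\sA^\top&=\sA N_2+\sB N_1^\top,\\
(N_3+\rho_0)\sA+N_1^\top\sD&=\sD N_1+\sA^\top(N_3+\rho_0).
\end{align*}
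The terms of degree $0$ in the first line give $\sB=0$. The terms of degree $1$ in the third give $\sA=\sA^\top$. The second line then says that $[\sA,\sT]=0$, and the first becomes $\sD=[\sS,\sA]$. As $\sD$ is symmetric, $[\sA,\sS+\sS^\top]=0$. It follows that
\[[\sA,\sS^\top\sT^{-1}\sS]=\sD\sT^{-1}\sS-\sS^\top\sT^{-1}\sD=N_1^\top\sD-\sD N_1.\]
By the third line the right-hand side equals $[\sA,N_3]$. Hence $[\sA,\sQ]=0$.

\smallskip
\emph{Step 3: conclusion.} From $\sD e=0$ we get
\begin{equation}\label{Aeta}
\sT\sA\eta=a\sS\eta.
\end{equation}
Multiply by $a$, and use $\sA e=a\eta$ and $\sS^\top\eta=\sQ e$. We obtain
\[\big(\sT\sA^2-a(\sS+\sS^\top)\sA+a^2\sQ\big)e=0.\]
The matrix in parentheses preserves each eigenspace of $\sA$. On the eigenspace with eigenvalue $\mu$, it equals $\bC_0(\mu e-a\eta,\mu e-a\eta)$. If $a\neq0$ and $\eta\neq0$, the matrix is therefore positive definite, which is impossible. Thus $a=0$.

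Now \eqref{AD} and \eqref{Aeta} give $\sA(\eta)e=\sA(\eta)\eta=0$. The trilinear form $(z,z',\eta)\mapsto z\cdot\sA(\eta)z'$ on $e^\perp$ is symmetric in $z,z'$ and antisymmetric in $z',\eta$, so it vanishes. Hence $\sA=0$, $\sD=0$ and $\dot N=0$. This gives $\dot\sT=\dot\sS=\dot\sQ=0$ for all $\eta$. By \eqref{chr}, $m=0$.
\end{proof}

\subsection{Wave packets}
In a variable medium the eigenvalue $\omega^2$ may split into several eigenvalues that cross. The next result treats them together.

\begin{prop}\label{cone}
Let $(p,w)$ be a regular plane wave of $m_0$ with velocity $v$. Let $\omega_0,\kappa>0$ and $k_0=\omega_0p$. There exist $r,\eps>0$ and $f_0\in\mathcal C_0^\infty(0,\infty)$ such that $f_0(\Gamma(k))=\Pi(k)$ for $|k-k_0|\leq r$ and the following holds. If $\hat\Phi\in\mathcal C_0^\infty(\{|k-k_0|<r\})$ and $m$ satisfies \eqref{H}, then the solution $u=u_{m^\lambda}$ given by \eqref{packet} satisfies
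\begin{equation}\label{tail}
\norm{(u,du)(s)}_{L^2(\{|y-sv|\geq\kappa|s|\})}\leq C\jp s^{-7/4},\qquad|s|\leq\lambda T.
\end{equation}
For a constant medium $m$, this holds for all $s\in\R$.
\end{prop}

\begin{proof}
Write $L=L_{m^\lambda}$ and $U=U_{m^\lambda}$. Take $f_0=1$ near $\omega_0^2$. Choose $f_0$, $f$, $G$ as in Section 4, with $\operatorname{supp}f$ containing no other eigenvalue of $\Gamma(k_0)$. Let $\chi$ be a real cutoff with $|\nabla\chi|\leq C/r$, equal to $1$ on the cube of center $k_0$ and half-side $4r$, and supported in the cube of half-side $8r$. For small $r$ we have $f_0(\Gamma(k))=f(\Gamma(k))=\Pi(k)$ on $\operatorname{supp}\chi$. We will fix $r$ first and then $\eps$.

\smallskip
\emph{Step 1: a linear weight in frequency.} Let $X=\pm(D_j-k_{0,j})$. Theorem \ref{carl}(i) and \eqref{fc3} give $\norm{\one(X\geq2r)U(0)}\leq C\lambda^{-4}$.

Apply Theorem \ref{carl}(ii) with $H=G(L)$, $a=2r$, $R=r$, $N=4$ and $\ell=\lambda^{-1/16}$. By \eqref{fc3}, the drift $C_0c|s|$ is at most $C\eps T$, and this is less than $r$ for small $\eps$. Hence
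\[\norm{\one(X\geq4r)U(s)}\leq C\big(\lambda^{-4}+e^{-r\lambda^{1/16}}+\lambda^{1+\frac14-4}\big)\leq C\lambda^{-11/4}.\]
The same argument applies to $G(L)U$, with $Gf_0$ in place of $f_0$. Therefore
\begin{equation}\label{freq}
\norm{(1-\chi(D))U(s)}+\norm{(1-\chi(D))G(L)U(s)}\leq C\lambda^{-11/4}.
\end{equation}

\smallskip
\emph{Step 2: a generator with small velocity.} Put
\[\omega_*(k)=\omega_0+v\cdot(k-k_0),\qquad Y=G(L)-\omega_*(D),\qquad P=\chi(D)f(L).\]
The operators $YP$ and $P^*Y$ are bounded, and
\[K=YP+P^*Y-P^*YP\]
is bounded and self-adjoint. Let $Z=PU=\chi(D)U$. By \eqref{freq}, with errors measured in $L^2$,
\[KZ=KU+O(\lambda^{-11/4}),\qquad KU=YZ+P^*Y(U-Z)=YZ+O(\lambda^{-11/4}).\]
Also $i\pd_sZ=\chi(D)G(L)U=G(L)Z+O(\lambda^{-11/4})$. Thus
\begin{equation}\label{mod}
i\pd_sZ=(\omega_*(D)+K)Z+O(\lambda^{-11/4}).
\end{equation}

When $m=m_0$, the operator $K$ is the Fourier multiplier with symbol
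\[(2\chi-\chi^2)(\omega-\omega_*)\Pi.\]
On $\operatorname{supp}\chi$ we have $\omega-\omega_*=O(r^2)$ and $\nabla(\omega-\omega_*)=O(r)$. So the gradient of this symbol is $O(r)$. For general $m$, \eqref{fc1} and Leibniz's rule give
\[|K|_{y_j,1}\leq Cr+C_r\eps,\qquad|K|_{y_j,N}\leq C_{r,N},\]
where $C$ does not depend on $r$. Put $\kappa'=\kappa/(4\sqrt n)$. We choose $r$, and then $\eps$, so that $C_0|K|_{y_j,1}\leq\kappa'$.

\smallskip
\emph{Step 3: a linear weight in space.} The function $V(s)=e^{is\omega_*(D)}Z(s)$ equals $Z(s,y+sv)$ up to a factor of modulus one. By \eqref{mod},
\[i\pd_sV=K(s)V+O(\lambda^{-11/4}),\]
where $K(s)$ is the conjugate of $K$ by a translation. This family is norm continuous, and $|K(s)|_{y_j,N}=|K|_{y_j,N}$.

Let $X=\pm y_j$ and $1\leq|s|\leq\lambda T$. Since $\Phi$ is a Schwartz function, Theorem \ref{carl}(i) gives $\norm{\one(X\geq\kappa'|s|)V(0)}\leq C|s|^{-2}$. Apply Theorem \ref{carl}(ii) with $a=R=\kappa'|s|$, $\ell=|s|^{1/2}$ and $N=6$, and use Duhamel's formula for the error term. We get
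\[\norm{\one(X\geq3\kappa'|s|)V(s)}\leq C\big(|s|^{-2}+e^{-\kappa'|s|^{1/2}}+|s|\lambda^{-11/4}\big)\leq C|s|^{-7/4}.\]
By \eqref{freq}, the same bound holds for $U(s)$ on $\{\pm(y_j-sv_j)\geq3\kappa'|s|\}$. By \eqref{du}, \eqref{fc1} and Theorem \ref{carl}(i), it holds for $(u,du)(s)$ on $\{\pm(y_j-sv_j)\geq4\kappa'|s|\}$. These $2n$ half-spaces cover $\{|y-sv|\geq\kappa|s|\}$, which proves \eqref{tail}. The case $|s|\leq1$ is immediate.

For a constant medium $u$ does not depend on $\lambda$, so we may let $\lambda\to\infty$.
\end{proof}

\section{Uniqueness and stability result}

In this section we put
\[m=(m_1-m_2)\one_\Omega,\qquad\delta=\norm{\Lambda_{m_1}-\Lambda_{m_2}}_*,\]
and $\norm\cdot_\infty$ is the norm of $L^\infty(\R^n)$. We first prove a local form of the theorem.

\begin{prop}\label{local}
For each $m_0\in\E_0$ there exist $\eps_0,C>0$ such that \eqref{stab} holds whenever $\norm{m_j}_{\mathcal C^4(\overline\Omega)}\leq M$ and $\norm{m_j-m_0}_{\mathcal C^1(\overline\Omega)}\leq\eps_0$ for $j=1,2$.
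\end{prop}

We extend $m_1$ and $m_2$ separately so that both satisfy \eqref{H}. The two extensions need not agree outside $\Omega$. Fix an even function $\psi\in\mathcal C_0^\infty(\{1/2<|\xi|<2\})$ with $\sum_{\lambda\in2^{\mathbb Z}}\psi(\xi/\lambda)=1$ for $\xi\neq0$, and put
\[\Delta_\lambda=\psi(D/\lambda),\qquad S_{\lambda_0}=1-\sum_{\lambda>\lambda_0}\Delta_\lambda.\]

\subsection{Recovery of the high frequencies}

\begin{lem}\label{high}
If $\eps$ is small enough, then for all $\lambda\in2^{\mathbb Z}$,
\begin{equation}\label{hi}
\norm{\Delta_\lambda m}_\infty\leq C\big(\lambda^{-1/5}\norm m_\infty+\lambda^5\delta\big).
\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1: products of packets.} Fix $\xi_0$ with $1/2\leq|\xi_0|\leq2$, and an $e$-couple for $e=\xi_0/|\xi_0|$. Choose $\omega_0>0$ so that the vectors $k_j=\omega_0p_j$ satisfy $k_1-k_2=\xi_0$. Since $T>2\operatorname{Diam}(\Omega)/c_0$, there are small $\kappa,d>0$ with
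\begin{equation}\label{kd}
2\kappa<|v_1-v_2|,\qquad(c_0-\kappa)(T/2-d)\geq\operatorname{Diam}(\Omega)+d.
\end{equation}
Apply Proposition \ref{cone} to both plane waves. Take $\hat\Phi_j=\rho_0^{1/2}\varphi_jw_j$, where $\varphi_j\geq0$ is smooth, positive at $k_j$, and supported near $k_j$.

Any pair of media gives packets $u_1,u_2$. These define an $\E^*$-valued function $Z(s,y)$ by
\[Z(s,y)m'=m'[u_1,\overline{u_2}](s,y),\qquad m'\in\E.\]
We write $Z^\lambda$, $Z^{x_0}$ and $Z^0$ for the functions obtained from the pairs
\[(m_1^\lambda,m_2^\lambda),\qquad(m_1(x_0),m_2(x_0)),\qquad(m_0,m_0).\]
The balls $\{|y-sv_j|<\kappa|s|\}$, $j=1,2$, are disjoint. So \eqref{tail} and the Cauchy--Schwarz inequality give
\begin{equation}\label{Z}
\norm{Z(s)}_{L^1(\R^n)}\leq C\jp s^{-7/4}.
\end{equation}
This holds for $|s|\leq\lambda T$ in the first case, and for all $s$ in the other two. In particular,
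\[W^{x_0}=\int_\R Z^{x_0}ds,\qquad W^0=\int_\R Z^0ds\]
belong to $L^1(\R^n)$. Their Fourier transforms are supported in $\operatorname{supp}\varphi_1-\operatorname{supp}\varphi_2$, a small neighborhood of $\xi_0$.

For $S\geq1$, Lemma \ref{freeze} and \eqref{Z} give $\norm{W^{x_0}-W^0}_{L^1}\leq C(\eps S^2+S^{-3/4})$. With $S=\eps^{-1/3}$ this yields
\begin{equation}\label{W1}
\norm{W^{x_0}-W^0}_{L^1}\leq C\eps^{1/4}.
\end{equation}
In the same way, splitting the integral at $|s|=\lambda^{4/15}$, we obtain for $\lambda\geq1$
\begin{equation}\label{W2}
\Big\lVert\int_{|s|\leq\lambda T/2}Z^\lambda ds-W^{x_0}\Big\rVert_{L^1}\leq C\lambda^{-1/5}.
\end{equation}

\smallskip
\emph{Step 2: ellipticity.} For the medium $m_0$ we have
\[\hat u_j(s,k)=e^{-is\omega_j(k)}\varphi_j(k)w_j(k),\qquad w_j(k)=\Pi_j(k)w_j.\]
The gradient of $k\mapsto\omega_1(k)-\omega_2(k-\xi)$ is close to $v_1-v_2\neq0$ on the relevant set. Therefore
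\[\widehat{W^0}(\xi)=(2\pi)^{1-n}\int\delta_0\big(\omega_1(k)-\omega_2(k-\xi)\big)\,\varphi_1(k)\varphi_2(k-\xi)\,\mathfrak b(k,k-\xi)\,dk,\]
where $\delta_0$ is the Dirac mass and
\[\mathfrak b(k,k')(\rho,\bC)=w_2(k')\cdot\bC(k',k)w_1(k)-\rho\,\omega_1(k)\omega_2(k')\,w_1(k)\cdot w_2(k').\]
Thus $\widehat{W^0}\in\mathcal C_0^\infty$. Its value at $\xi_0$ is a positive multiple of an average of $\mathfrak b$ near $(k_1,k_2)$. As the supports of the $\varphi_j$ shrink, this average tends to $\omega_0^2b$, where $b$ is the form \eqref{b}.

By Proposition \ref{span}, we can choose finitely many couples and cutoffs for which the forms $\widehat{W^0}(\xi)$ span $\E^*$ at $\xi_0$, and hence near $\xi_0$. By compactness, there is a finite family $W^0_\nu$ with this property at every point of $\operatorname{supp}\psi$. We fix this family, and take $\eps$ so small that Proposition \ref{cone} applies to all its packets. Inverting the Gram matrix of the forms $\beta_\nu(\xi)=\widehat{W^0_\nu}(-\xi)$, we find vector-valued functions $a_\nu\in\mathcal C_0^\infty$ with $\psi I=\sum_\nu a_\nu\beta_\nu$. Consequently
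\begin{equation}\label{ell}
\norm{\Delta_\lambda m}_\infty\leq C\sum_\nu\sup_{x_0\in\R^n}\Big|\int W^0_\nu(y)\,m(x_0+y/\lambda)\,dy\Big|.
\end{equation}

\smallskip
\emph{Step 3: use of the data.} Fix $\nu$, and let $\lambda\geq1$. If $\operatorname{dist}(x_0,\Omega)>d$, the integral in \eqref{ell} is $O(\lambda^{-1}\norm m_\infty)$, because $W^0_\nu$ is a Schwartz function. Assume now that $\operatorname{dist}(x_0,\Omega)\leq d$.

Let $u_j$ be the packets for $m_j^\lambda$, and let $\Omega_\lambda$ be the image of $\Omega$ under \eqref{scale}. If $t\in[0,d]\cup[T-d,T]$ and $y\in\Omega_\lambda$, then \eqref{kd} gives $|y-sv_j|\geq\kappa|s|$. At these times, by \eqref{tail},
\begin{equation}\label{small}
\norm{(u_j,du_j)(s)}_{L^2(\Omega_\lambda)}\leq C\lambda^{-7/4}.
\end{equation}
Let $\vartheta(t)$ be smooth, equal to $0$ near $t=0$ and to $1$ for $t\geq d$. Let $u_1^\sharp$ be the solution for $m_1$ in $Q$ with zero initial data and boundary value $\vartheta u_1$.

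In the variables \eqref{scale}, the function $u_1^\sharp-\vartheta u_1$ has zero initial and boundary data. By \eqref{small}, its source is $O(\lambda^{-11/4})$ in $L^2(\Omega_\lambda)$, and it is supported in a time interval of length $\lambda d$. So \eqref{energy} and \eqref{small} give
\[\sup_{|s|\leq\lambda T/2}\norm{du_1^\sharp(s)-du_1(s)}_{L^2(\Omega_\lambda)}\leq C\lambda^{-7/4}.\]
Reversing time, we obtain a solution $u_2^\sharp$ for $m_2$ that vanishes near $t=T$ and approximates $\overline{u_2}$ with the same bound.

In the original variables $\norm{u_j}_{H^3(Q)}\leq C\lambda^{3-n/2}$, and so the traces of $u_j^\sharp$ satisfy the same bound in $H^2(\Sigma)$. Apply Proposition \ref{ident} to $u_1^\sharp,u_2^\sharp$. The change of variables \eqref{scale} contributes a factor $\lambda^{n-1}$, and we get
\[\Big|\int_{|s|\leq\lambda T/2}\int Z^\lambda(s,y)\,m(x_0+y/\lambda)\,dyds\Big|\leq C\big(\lambda^5\delta+\lambda^{-3/4}\norm m_\infty\big).\]
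By \eqref{W2},
\begin{equation}\label{data}
\Big|\int W^{x_0}_\nu(y)\,m(x_0+y/\lambda)\,dy\Big|\leq C\big(\lambda^5\delta+\lambda^{-1/5}\norm m_\infty\big).
\end{equation}

\smallskip
\emph{Step 4: absorption.} The Fourier transforms of $W_\nu^{x_0}-W_\nu^0$ are supported in a fixed compact subset of $\R^n\setminus\{0\}$. When we integrate against these kernels, we may therefore replace $m$ by $\sum_{|j|\leq j_0}\Delta_{2^j\lambda}m$, with $j_0$ fixed. From \eqref{W1}, \eqref{ell} and \eqref{data},
\[\norm{\Delta_\lambda m}_\infty\leq C\eps^{1/4}\max_{|j|\leq j_0}\norm{\Delta_{2^j\lambda}m}_\infty+C\big(\lambda^{-1/5}\norm m_\infty+\lambda^5\delta\big).\]
For $\lambda<1$ this inequality holds trivially.

Assume $m\neq0$, take $\delta'>\delta$, and put $h_\lambda=\lambda^{-1/5}\norm m_\infty+\lambda^5\delta'$. The number $\Theta=\sup_\lambda h_\lambda^{-1}\norm{\Delta_\lambda m}_\infty$ is finite, and we have just shown that $\Theta\leq C2^{5j_0}\eps^{1/4}\Theta+C$. For small $\eps$ this bounds $\Theta$ independently of $\delta'$, and \eqref{hi} follows.
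\end{proof}

\subsection{Recovery of the low frequencies}
Let $(p_j,w_j)$ be a plane wave of a constant medium $m_j^0\in\E_0$, for $j=1,2$. Fix $d>0$ with $d<T/2-\operatorname{Diam}(\Omega)/c_0$. For $x_*\in\overline\Omega$ and $F_j\in\mathcal C_0^\infty(-d,d)$, consider the pulses
\[u_j^0(t,x)=w_jF_j\big(t-T/2-p_j\cdot(x-x_*)\big).\]
They vanish on $\overline\Omega$ for $t$ near $0$ and near $T$. For $h\in L^\infty(\Omega;\E)$, put
\[I(h)=\int_Qh[u_1^0,u_2^0]\,dxdt.\]

Let $u_j$ solve \eqref{wave} for $m_j$ with the same boundary value as $u_j^0$, forward in time for $j=1$ and backward for $j=2$. By \eqref{energy}, $\norm{u_j-u_j^0}_{H^1(Q)}\leq C\norm{m_j-m_j^0}_{\mathcal C^1}$. Proposition \ref{ident} then gives
\begin{equation}\label{pulse}
|I(m)|\leq C\delta+C\norm m_\infty\max_j\norm{m_j-m_j^0}_{\mathcal C^1},
\end{equation}
where $C$ depends on the pulses.

\begin{lem}\label{radon}
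Let $p_1\neq p_2$, and let $b$ be the form \eqref{b}. If $I(h)=0$ for all $x_*,F_1,F_2$, then $b(\hat h(\xi))=0$ for all $\xi\in\R(p_1-p_2)$.
\end{lem}

\begin{proof}
Let $\mu$ be the image of the measure $b(h(x))\one_\Omega\,dx$ under the map $x\mapsto(p_1-p_2)\cdot x$. With $\sigma_*=(p_1-p_2)\cdot x_*$, we have
\[I(h)=\iint F_1'(\tau-\sigma+\sigma_*)F_2'(\tau)\,d\tau\,d\mu(\sigma).\]
Letting $F_2$ tend to a Dirac mass, we find that $\mu''=0$ near $\sigma_*$. The points $\sigma_*$ cover $\operatorname{supp}\mu$, so $\mu''=0$ on $\R$. Since $\mu$ has compact support, $\mu=0$. Taking its Fourier transform gives the claim.
\end{proof}

\begin{lem}\label{low}
For each $\lambda_0$ there is $C$ such that, under \eqref{H},
\[\norm{S_{\lambda_0}m}_\infty\leq\big(\tfrac14+C\eps\big)\norm m_\infty+C\delta.\]
\end{lem}

\begin{proof}
Take $m_1^0=m_2^0=m_0$. By Lemma \ref{radon} and Proposition \ref{span}, a function $h$ annihilated by all the functionals $I$ satisfies $\hat h(\xi)=0$ for all $\xi\neq0$, so $h=0$.

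The operator $S_{\lambda_0}$ is continuous from the unit ball of $L^\infty(\Omega)$, with its weak-$*$ topology, to $L^\infty(\R^n)$. Hence the set
\[\{h:\ \norm h_\infty\leq1,\ \norm{S_{\lambda_0}h}_\infty\geq1/4\}\]
is weak-$*$ compact, and it does not contain $0$. There are thus finitely many functionals $I_\nu$ such that $\sum_\nu|I_\nu|$ has a positive lower bound on this set. It follows that
\[\norm{S_{\lambda_0}h}_\infty\leq\tfrac14\norm h_\infty+C\sum_\nu|I_\nu(h)|\]
for all $h\in L^\infty(\Omega;\E)$. We conclude by \eqref{pulse}.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Proposition \ref{local}]
Let $x\in\overline\Omega$ and $\mu\geq1$. There is a ball of radius $c/\mu$ contained in $\Omega$ and within distance $C/\mu$ of $x$. Let $\phi\geq0$ be a rescaled bump function supported in this ball, with integral $1$. Then
\[|(m_1-m_2)(x)|\leq\Big|\int m\phi\Big|+\frac C\mu,\qquad\Big|\int(\Delta_\lambda m)\phi\Big|\leq C\norm{\Delta_\lambda m}_\infty\min\big(1,(\mu/\lambda)^6\big).\]
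Summing \eqref{hi} over $\lambda>\lambda_0$, we obtain
\[\norm m_\infty\leq\norm{S_{\lambda_0}m}_\infty+C\lambda_0^{-1/5}\norm m_\infty+C\mu^5\delta+C\mu^{-1},\]
with $C$ independent of $\lambda_0$. Fix $\lambda_0$ so that $C\lambda_0^{-1/5}\leq1/4$. Then use Lemma \ref{low}, decreasing $\eps$ once more. This gives
\[\norm m_\infty\leq C(\mu^5\delta+\mu^{-1}).\]
If $0<\delta\leq1$, take $\mu=\delta^{-1/6}$. If $\delta=0$, let $\mu\to\infty$. If $\delta>1$, the estimate follows from the bound on $m_1$ and $m_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that the theorem is false. Then there are $m_1^k,m_2^k\in\mathcal A_{1/k}$ with
\[\norm{m_1^k-m_2^k}_{L^\infty(\Omega)}>k\delta_k^{1/6},\qquad\delta_k=\lVert\Lambda_{m_1^k}-\Lambda_{m_2^k}\rVert_*.\]
In particular $\delta_k\to0$. Along a subsequence, $m_j^k$ converges in $\mathcal C^1$ to a constant $m_j^0=(\rho_j,\bC_j)\in\E_0$. If we show that $m_1^0=m_2^0$, Proposition \ref{local} gives a contradiction.

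Passing to the limit in \eqref{pulse}, we get $I(m_1^0-m_2^0)=0$ for all pulses. Lemma \ref{radon}, at $\xi=0$, gives $b(m_1^0-m_2^0)=0$ whenever $p_1\neq p_2$. Fix a unit vector $e$ and take $p_j=\sigma_je$, so that $\bC_j(e,e)w_j=\rho_j\sigma_j^{-2}w_j$. Then
\[b(m_1^0-m_2^0)=(\sigma_2-\sigma_1)\Big(\frac{\rho_1}{\sigma_1}+\frac{\rho_2}{\sigma_2}\Big)\,w_1\cdot w_2 .\]
With $\sigma_1,\sigma_2>0$, this shows that eigenvectors of $\rho_1^{-1}\bC_1(e,e)$ and $\rho_2^{-1}\bC_2(e,e)$ with different eigenvalues are orthogonal. These two symmetric matrices are therefore equal. We may then take $w_2=w_1$ and $\sigma_2=-\sigma_1$, which gives $\rho_1=\rho_2$. Hence $\bC_1(e,e)=\bC_2(e,e)$ for every $e$, and $\bC_1=\bC_2$ by \eqref{chr}.
\end{proof}

\end{document}
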